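\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{step}{Step}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ct}{\chi_{\rm top}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\numberwithin{equation}{section}

\title[A linear bound on the number of rational and elliptic curves]
{A linear bound on the number of rational and elliptic curves on surfaces
of irregularity at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a complex minimal surface $S$ of general type with at least two
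independent holomorphic $1$-forms. We show that the sum of the canonical
degrees of \emph{all} the rational and elliptic curves of $S$, and also the
number of these curves, are at most $cK_S^2$, where $c$ is an absolute
constant. The order of growth is optimal. In any dimension $n$, we show that
if the Albanese image of $X$ is an $n$-fold of general type, then a single
$m$-canonical divisor contains all the entire curves of $X$ and all its
positive dimensional subvarieties that are not of general type, with $m$ an
explicit function of $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a minimal surface of general type. We call an irreducible curve
$C\subset S$, possibly singular, \emph{special} if its geometric genus is $0$
or $1$. The \emph{total degree} of a set of curves is the sum of their
canonical degrees $K_SC$.

Lang conjectured that $S$ has only finitely many special curves. The subject
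of this note is the quantitative problem: how many can there be, in terms of
the invariants of $S$? For irregularity $q\ge 2$ we determine the order of
growth:

\begin{thm}\label{main}
There is an absolute constant $c$ such that for every minimal surface $S$ of
general type with $q(S)\ge 2$:
\begin{enumerate}
\item the total degree of the special curves of $S$ is at most $cK_S^2$;
\item the number of special curves of $S$ is at most $cK_S^2$.
\end{enumerate}
\end{thm}

By \cite{nwy}, every entire curve of such a surface lies on a special curve.
So Theorem \ref{main} places all the entire curves of $S$ on one algebraic
curve of canonical degree at most $cK_S^2$.

Earlier bounds concern mostly one curve at a time. For $q\ge 2$, Lu \cite{lu}
bounded the canonical degree of each special curve linearly in $K_S^2$ and
deduced finiteness. Mendes Lopes and Pardini \cite{mp} extended his bound to
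all curves of geometric genus less than $q$. For $K_S^2>c_2(S)$ there is an
effective degree bound due to Miyaoka \cite{miyaoka}. Finiteness on every
surface of general type has recently been obtained as a consequence of work of
OpenAI on Vojta's conjecture; see Guo, Hou and Xie \cite[Theorem 1.1]{ghx}.
Passing from a degree bound to a count, by listing the possible numerical
classes, costs a factor that is at least exponential in the Picard number. The
bound of Chinburg and Stover \cite{cs} on the number of negative curves of
genus less than $q/2$ is exponential in the Picard number as well. We know of
no polynomial bound in the literature for the two quantities of Theorem
\ref{main} that holds for all surfaces with $q\ge2$.

Part of the argument works in every dimension and gives an explicit constant.
Set
$$m_n:=1+n(2n+1)(n+1)^{n-1}.$$

\begin{thm}\label{higher}
Let $X$ be a smooth projective variety of dimension $n$ whose Albanese image
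has dimension $n$ and is of general type. Then there is a divisor in
$|m_nK_X|$ that contains every entire curve of $X$ and every positive
dimensional subvariety of $X$ that is not of general type.
\end{thm}

Intersecting with a nef class, one gets:

\begin{cor}\label{divisors}
Let $X$ be as in Theorem \ref{higher} and let $H$ be a nef divisor on $X$. Then
$$\sum_D H^{n-1}D\le m_nH^{n-1}K_X,$$
where $D$ runs over the prime divisors of $X$ that are not of general type. In
particular, if $K_X$ is nef then $\sum_D K_X^{n-1}D\le m_nK_X^n$.
\end{cor}

Lu and Miyaoka \cite{lumi} bounded divisors individually in terms of Chern
classes, and proved in this way that a variety of general type contains
finitely many smooth Fano, abelian or Calabi--Yau divisors. Corollary
\ref{divisors} assumes more on $X$, but it allows arbitrary singularities and
bounds all the divisors together.

The divisor of Theorem \ref{higher} is an analogue of the flecnode divisor with
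which Salmon bounded the number of lines on a surface in $\pp^3$. Its
construction rests on an osculation theorem of Landsberg \cite{landsberg}.

The main case of Theorem \ref{main} is the one where $S$ maps onto an abelian
surface. Each elliptic curve then lies in a fibre of a map to an elliptic
curve, and the Euler characteristic count used in \cite{mp} controls one such
map. But there can be infinitely many of these maps, and we have to treat them
simultaneously. To do so we look at the points where the elliptic curves meet
the ramification divisor. Intersections of high multiplicity are charged to
flexes of the branch curve by means of a volume estimate. Transversal
intersections are handled by one auxiliary pluricanonical form, which depends
polynomially on the direction of the curve. The use of auxiliary sections with
high order of contact along jets goes back, for entire curves, to Yamanoi
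\cite{yamanoi} and to Noguchi, Winkelmann and Yamanoi \cite{nwy}. What is needed
here is that the degrees of the section be independent of $S$.

\medskip
Neither bound of Theorem \ref{main} can be made sublinear in $K_S^2$, and $m_n$
cannot be replaced by a number independent of $n$. The constant $c$ could be
extracted from the proof, but it would be very large and we have not computed
it. We do not prove the analogue of Corollary \ref{divisors} in dimension
$n\ge3$ when the Albanese image is not of general type, and our method says
nothing about surfaces with $q\le 1$.

\medskip
The examples that justify the claims of optimality are in \S\ref{sec:examples}.

\medskip
\noindent{\bf Notation and conventions:}
The ground field is $\C$. A singular variety is of general type if a resolution
is. We write $g(C)$ for the geometric genus of an irreducible curve $C$, and
$\widetilde C$ for its normalization; a \emph{branch} of $C$ is a point of
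$\widetilde C$, or the corresponding germ of curve. The topological Euler
characteristic is $\ct$. An \emph{entire curve} is the image of a nonconstant
holomorphic map defined on $\C$.

A \emph{line} in an abelian variety is the image of an affine line of the
universal cover. Its Zariski closure is a translate of a nonzero abelian
subvariety. \emph{Linear coordinates} at a point are local primitives,
vanishing at that point, of a basis of holomorphic $1$-forms. Functions and
their pull backs are denoted by the same letter.

\section{Preliminaries}

The case distinction in the proofs comes from a theorem of Ueno.

\begin{prop}[see \cite{ueno}, Theorem 10.9]\label{ueno}
Let $Y$ be a positive dimensional subvariety of an abelian variety and let $B$
be the largest abelian subvariety with $Y+B=Y$. Then $Y/B$ is a point or is of
general type, and $Y$ is of general type if and only if $B=0$.
\end{prop}

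On a minimal surface of general type the system $|5K_S|$ is free and defines an
embedding away from the $(-2)$-curves (\cite{bombieri}). For the other standard
facts on surfaces used below we refer to \cite{bhpv}. Crude numerical estimates
will be enough.

\begin{lem}\label{numerical}
Let $S$ be a minimal surface of general type. Then:
\begin{enumerate}
\item $c_2(S)\le 41K_S^2$ and $b_2(S)\le 49K_S^2$.
\end{enumerate}
If moreover $\sum r_jR_j$ is an effective canonical divisor, with distinct
components $R_j$, and $J$ is any set of indices, then:
\begin{enumerate}\setcounter{enumi}{1}
\item $\sum_{j\in J}r_j(2g(R_j)-2)\le 2K_S^2$;
\item $\sum_{j\in J}(-R_j^2)\le 99K_S^2$, provided that the intersection matrix
of the $R_j$, $j\in J$, is negative definite.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\chi(\OO_S)\ge1$, Noether's inequality gives
$q\le p_g\le \frac12K_S^2+2$. Hence
$c_2=12\chi(\OO_S)-K_S^2\le 5K_S^2+36$ and $b_2=c_2-2+4q\le 7K_S^2+42$. This
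proves (i).

From $K_SR_j\ge r_jR_j^2$ and $K_SR_j\ge0$ we get $R_j^2\le K_SR_j$. So
$2g(R_j)-2\le 2K_SR_j$ by adjunction, and (ii) follows. In (iii) the set $J$ has
at most $b_2$ elements, and $-R_j^2\le K_SR_j+2$.
\end{proof}

The next statement is a version of the Euler characteristic count of
\cite[\S2]{mp} in which all the components of a fibre, of any multiplicity, are
counted at once.

\begin{prop}\label{pencil}
Let $S$ be a minimal surface of general type with a fibration $f\colon S\to B$
onto a curve of genus at least $2$. Then the total degree of the special curves
of $S$ is at most $2c_2(S)$.
\end{prop}

\begin{proof}
Special curves are contracted by $f$. Let $F$ be a smooth fibre, let
$G=\sum C_i$ be the reduced support of a singular fibre and set
$$t:=\sum_i\bigl(K_SC_i+2-2g(C_i)\bigr).$$
The $i$-th summand is at least $-C_i^2\ge0$. So the special components of $G$
have total degree at most $t$.

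Let $\delta$ be the sum of the $\delta$-invariants of the singular points of
$G$. A point with $b$ branches has $\delta$-invariant at least $b-1$, hence
$\ct(G)\ge\sum(2-2g(C_i))-\delta$. Since $-\ct(F)=K_SF\ge K_SG$, we get
$\ct(G)-\ct(F)\ge t-\delta$. Adjunction for $G$ reads $t=2\delta-G^2$, and
$G^2\le0$. Therefore
$$\ct(G)-\ct(F)\ge t/2.$$
Now sum over the singular fibres, and use
$c_2(S)=\ct(B)\ct(F)+\sum_G(\ct(G)-\ct(F))$ together with $\ct(B)\ct(F)>0$.
\end{proof}

Finally, here is Landsberg's theorem in the form that we need. Its proof is
short, so we include it.

\begin{lem}[see \cite{landsberg}]\label{osculation}
Let $U\subset\C^n$ be open, let $\phi\colon U\to\C^q$ be a holomorphic
embedding and let $\xi\colon U\to\C^n\setminus\{0\}$ be holomorphic. Set
$\eta(x):=d\phi_x(\xi(x))$ and assume that
$$\phi(x+t\xi(x))=\phi(x)+t\eta(x)+O(t^{n+2})\qquad\text{for all }x\in U.$$
Then $\phi(x)+t\eta(x)\in\phi(U)$ for all $x\in U$ and all small $t$.
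\end{lem}

\begin{proof}
Set $\Psi(x,t):=\phi(x)+t\eta(x)$. The minors of size $n+1$ of $d\Psi$ are
polynomials of degree at most $n$ in $t$. Modulo $t^{n+1}$ they agree with the
corresponding minors for the map $(x,t)\mapsto\phi(x+t\xi(x))$, which has rank
at most $n$. So they vanish identically. Then $\Psi$ has constant rank $n$ near
$t=0$, and its image is locally an $n$-dimensional manifold containing an open
subset of $\phi(U)$. The two therefore coincide locally.
\end{proof}

\section{The proof of Theorem \ref{higher}}

Let $a\colon X\to A:=\Alb(X)$ be the Albanese map and let $Y$ be its image.
Choose a basis $\alpha_1,\dots,\alpha_q$ of $H^0(\Omega^1_X)$ such that
$s:=\alpha_1\wedge\dots\wedge\alpha_n\ne0$, and set $R:=\divi(s)\in|K_X|$. Let
$x_1,\dots,x_q$ be local primitives of the $\alpha_i$. The first $n$ of them
are local coordinates on $X\setminus R$. The dual vector fields
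$\partial_1,\dots,\partial_n$ are rational vector fields on $X$ with poles
bounded by $R$.

For $n<l\le q$ and $2\le j\le n+1$ consider
$$F_{l,j}(x,\xi):=(\xi_1\partial_1+\dots+\xi_n\partial_n)^jx_l .$$
This is a form of degree $j$ in $\xi\in\C^n$ whose coefficients are rational
functions on $X$. The functions $\partial_ix_l$ have poles bounded by $R$, and
$\partial_i$ maps $H^0(\OO_X(bR))$ to $H^0(\OO_X((b+2)R))$. Hence all the
coefficients of the $F_{l,j}$ lie in $H^0(\OO_X((2n+1)R))$.

We claim that for some $x_0\in X\setminus R$ the forms $F_{l,j}(x_0,\cdot)$ have
no common zero in $\pp^{n-1}$. If not, then on a small open subset of
$X\setminus R$ one can choose a common zero $\xi(x)$ that depends
holomorphically on $x$. By Lemma \ref{osculation}, applied to
$\phi=(x_1,\dots,x_q)$, through every point of a nonempty analytically open
subset of $Y$ there is a line contained in $Y$. This open subset is therefore
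covered by the closed algebraic sets $\{p\in Y: p+B\subset Y\}$, where $B$ runs
over the countably many nonzero abelian subvarieties of $A$. By Baire's theorem
one of these sets is $Y$. This contradicts Proposition \ref{ueno} and proves
the claim.

The forms $\xi_i^{\,n+1-j}F_{l,j}$ all have degree $n+1$, and at $x_0$ they have
no common zero. So there are $n$ linear combinations of them, with constant
coefficients, that have no common zero at $x_0$. Their resultant $\Phi$ is a
nonzero rational function on $X$. It is homogeneous of degree $n(n+1)^{n-1}$ in
the coefficients, hence $\Phi\in H^0(\OO_X((m_n-1)R))$. Thus
$$D:=\divi(\Phi)+m_nR$$
is a member of $|m_nK_X|$ that contains $R$.

Let $W\not\subset R$ be a positive dimensional subvariety of $X$ such that
$a(W)$ is not of general type. By Proposition \ref{ueno}, $a(W)$ is covered by
lines. At a general point $x\in W$ the map $W\to a(W)$ is a local isomorphism,
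so a germ of line through $a(x)$ lifts to $W$. Its tangent vector is a common
zero of the $F_{l,j}(x,\cdot)$. Hence $\Phi(x)=0$, and $W\subset D$.

This applies to every positive dimensional $W\not\subset R$ that is not of
general type, because $W\to a(W)$ is generically finite. It applies also when
$W\not\subset R$ is the Zariski closure of an entire curve, because then $a(W)$
is a translate of an abelian subvariety by the Bloch--Ochiai theorem
(\cite{kawamata}). Theorem \ref{higher} is proved.

\section{The proof of Theorem \ref{main}}\label{sec:proof}

Write $K:=K_S$ and let $a\colon S\to A$ be the Albanese map. A special curve
with $KC=0$ is a $(-2)$-curve, and there are at most $b_2(S)\le49K^2$ of these.
So (ii) follows from (i) after enlarging $c$, and we prove (i).

\begin{step}{\em We may assume that $A$ is a surface and that $a$ is
surjective.}\smallskip\\
Apply Proposition \ref{ueno} to $Y=a(S)$. If $Y/B$ is a surface, then $Y$ is a
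surface of general type and the total degree is at most $m_2K^2=31K^2$ by
Corollary \ref{divisors}. If $Y/B$ is a curve, then $S$ is fibred over a curve
of genus at least $2$ and the total degree is at most $82K^2$ by Proposition
\ref{pencil} and Lemma \ref{numerical}. If $Y/B$ is a point, then $Y=A$, and
$\dim A=2$ because $q\ge2$.
\end{step}

Let $s$ be the pull back of a nonzero $2$-form of $A$, and let
$R=\sum r_jR_j\in|K|$ be its divisor, that is, the ramification divisor of $a$.
The components of $R$ have total degree at most $K^2$. They include the curves
contracted by $a$, and so all the rational curves. It remains to bound the
total degree of an arbitrary finite set $\mathcal C$ of curves of geometric
genus $1$ not contained in $R$.

For $C\in\mathcal C$ the map $\widetilde C\to A$ is an \'etale cover of a
translate of an elliptic subgroup. We denote by $v_C\in\pp^1:=\pp(T_0A)$ the
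direction of this subgroup. A \emph{contact} is a branch $\gamma$ of a curve of
$\mathcal C$ centred at a point $x\in R$. Its \emph{order} $\mu(\gamma)$ is the
local intersection number of $\gamma$ and $R$, and the contact is \emph{simple}
if $\mu(\gamma)=1$. The orders of the contacts of $C$ add up to $KC$.

Given a contact $\gamma$ of $C$, take linear coordinates $(u,y)$ at $a(x)$ such
that $a(C)=\{y=0\}$. Then $u$ is a coordinate on $\gamma$. So $\gamma$ is
smooth, and there are coordinates $(u,z)$ on $S$ at $x$ in which
\begin{equation}\label{local}
\gamma=\{z=0\},\quad y=z\,h(u,z),\quad R=\divi(y_z),\quad
\mu(\gamma)=\ord_{u=0}h(u,0).
\end{equation}
The image of $da_x$ is $v_C$. In particular all the contacts centred at $x$
have the same direction, and they are branches of $\{y=0\}$.

Call a component $R_j$ \emph{curved} if $a(R_j)$ is neither a point nor a line.
For a branch $P$ of a curved component, there are linear coordinates $(u,y)$ at
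its image with $\ord_Pu<\ord_Py<\infty$. The line $\{y=0\}$ and the integers
$e_P:=\ord_Pu$ and $f_P:=\ord_Py$ depend only on $P$. We say that $P$ is a
\emph{flex} if $f_P\ge3$; this includes the cuspidal branches. We write
$r_P:=r_j$.

\begin{step}{\em One has $\sum r_Pf_P\le18K^2$, where the sum is over all
flexes.}\label{st:flex}\smallskip\\
If $R_j$ is curved, two independent $1$-forms of $A$ remain independent on
$\widetilde R_j$. Their Wronskian is a nonzero section of
$3K_{\widetilde R_j}$, and it vanishes at $P$ to order $e_P+f_P-3$. At a flex
this order is at least $f_P-2\ge f_P/3$. So the sum of the $f_P$ over the flexes
of $R_j$ is at most $9(2g(R_j)-2)$, and Lemma \ref{numerical} (ii) gives the
claim.
\end{step}

\begin{step}{\em The orders of the contacts with $\mu\ge3$ add up to at most
$54K^2$.}\label{st:high}\smallskip\\
Fix a point $p\in A$ and a line $\{y=0\}$ through it, with $(u,y)$ linear
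coordinates at $p$. Let $\Gamma$ be the set of contacts of order at least $3$
that map to the germ of this line at $p$. We parametrize each of them by $u$.

Fix a small $\delta>0$. For $0<|u|<\varepsilon$, with $\varepsilon$ small, the
curve $S_u:=a^{-1}(\{u\}\times\{|y|<\delta\})$ is smooth and is a finite cover
of the disc $|y|<\delta$. This cover is ramified exactly at $S_u\cap R$, with
ramification index $r_j+1$ at the points of $R_j$. The ramification points with
$y\ne0$ lie on the finitely many branches $P$ of $R$ over $p$ on which neither
$u$ nor $y$ vanishes identically. Such a branch meets $S_u$ in $\ord_Pu$
points, and at these points
\begin{equation}\label{slope}
|y|\asymp|u|^{\lambda_P}\ \text{ as }u\to0,
\qquad\text{where }\lambda_P:=\ord_Py/\ord_Pu .
\end{equation}

Let $\gamma\in\Gamma$. The point $\gamma(u)\in S_u$ is an unramified preimage of
$y=0$. Let $\rho_\gamma(u)\le\delta$ be the radius of the largest disc centred
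at $0$ over which the cover has a section $\psi_\gamma(u,\cdot)$ passing through
$\gamma(u)$. This section takes values in $S\setminus R$, where $a$ is \'etale.
Hence the set
$$\Omega:=\{(u,y):\ 0<|u|<\varepsilon,\ |y|<\rho_\gamma(u)\}$$
is open, and $\psi_\gamma\colon\Omega\to S\setminus R$ is holomorphic and
injective.

Choose $\tau\in H^0(5K)$ not vanishing at the centre of $\gamma$, and set
$H:=\tau/s^5$. The function $H$ is holomorphic on $S\setminus R$, and
$|H(\gamma(u))|^{2/5}\asymp|u|^{-2\mu(\gamma)}$ as $u\to0$. Up to a constant
factor, the Lebesgue integral of $|H\circ\psi_\gamma|^{2/5}$ over $\Omega$ is the
integral of the continuous volume form $|\tau|^{2/5}$ over
$\psi_\gamma(\Omega)\subset S$. So it is finite. The mean value inequality in
the variable $y$ then gives
$$\int_{0<|u|<\varepsilon}
\left(\frac{\rho_\gamma(u)}{|u|^{\mu(\gamma)-1}}\right)^2
\frac{i\,du\wedge d\bar u}{|u|^2}<\infty .$$
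The set $\Gamma$ is finite, and $|u|^{-2}$ is not integrable near $0$. So there
is a sequence of values $u\to0$ along which
\begin{equation}\label{small}
\rho_\gamma(u)=o\bigl(|u|^{\mu(\gamma)-1}\bigr)\qquad
\text{for all }\gamma\in\Gamma .
\end{equation}

Take $u$ far enough in this sequence. Then $\rho_\gamma(u)<\delta$. By
maximality, the closure of the image of $\psi_\gamma(u,\cdot)$ contains a
ramification point $Q_\gamma$ with $|y(Q_\gamma)|=\rho_\gamma(u)$. By
\eqref{slope} and \eqref{small}, the branch $P$ on which $Q_\gamma$ lies
satisfies $\lambda_P>\mu(\gamma)-1\ge2$. Therefore $P$ is a flex with tangent
line $\{y=0\}$, and
$$\mu(\gamma)<\lambda_P+1\le\frac{3f_P}{2e_P}.$$

If several contacts give the same point $Q\in P$, their sections are defined
over the same disc and have disjoint images. Near $Q$ the preimage of that open
disc consists of $r_P+1$ sectors, and each of the images contains one of them.
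So at most $r_P+1\le2r_P$ contacts give $Q$, and at most $2r_Pe_P$ contacts give
the branch $P$. Their orders add up to at most $3r_Pf_P$.

A flex determines the point $p$ and the line through it. Summing over all points
and lines, we get the claim from Step \ref{st:flex}.
\end{step}

The curves contracted by $a$ have negative definite intersection matrix. So by
Lemma \ref{numerical} (iii)
\begin{equation}\label{contracted}
\sum_{E\ \text{contracted}}(-E^2)\le99K^2 .
\end{equation}

\begin{step}{\em There are at most $216K^2$ contacts of order $2$.}
\label{st:two}\smallskip\\
Let $\gamma$ be such a contact, centred at $x$, and use the coordinates
\eqref{local}. The function $h$ has multiplicity at most $2$ at $x$, so at most
three contacts are centred at $x$.

Suppose first that $y$ does not vanish identically on some branch $P$ of $R$ at
$x$. Along $P$ we have $dy=zh_u\,du$, and both $z$ and $h_u$ vanish at $x$. So
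$\ord_Py\ge\ord_Pu+2$, and $P$ is a flex. By Step \ref{st:flex} there are at
most $6K^2$ flexes, hence at most $18K^2$ contacts of this kind.

Suppose now that $y$ vanishes on $R$ near $x$. Write $y=u^ky_0$ with $y_0$ not
divisible by $u$, and let $d$ be the order of $y_0(0,z)$ at $z=0$. For small
$u\ne0$, the function $y_0(u,\cdot)$ has $d$ zeros near $0$ and its derivative
has $d-1$, counted with multiplicity. By assumption every zero of the derivative
is a zero of the function. It follows that $y_0(u,\cdot)$ has only one distinct
zero. This is the simple zero $z=0$, so $d=1$. Thus $y$ is a unit times $u^kz$,
and $k=\mu(\gamma)=2$.

So $x$ lies on a contracted curve $E$ with $\ord_Eu=1$ and $\ord_Ey=2$. These
conditions show that $E$ determines the line $\{y=0\}$. The function $y$ is
holomorphic on a neighbourhood of $E$, hence $(\divi(y)-2E)E=-2E^2$. Each
contact of this second kind on $E$ contributes at least $1$ to the left hand
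side. By \eqref{contracted} there are at most $198K^2$ such contacts.
\end{step}

We turn to a simple contact $\gamma$, centred at $x$. In \eqref{local} we now
have $h_u(x)\ne0$, so $y$ has a nondegenerate critical point at $x$. Hence $R$
is reduced and smooth at $x$ and transversal to $\gamma$, and $y_u$ is a local
coordinate on $R$. For $x'\in R$ close to $x$, the image of $da_{x'}$ is spanned
by the vector $v(x'):=(1,y_u(x'))$, and the function $y-y_u(x')u$ has a
nondegenerate critical point at $x'$. One of the two branches of its level set
through $x'$ is close to $\gamma$. By the Morse lemma with parameters, this
gives arcs $\gamma_{x'}(t)$, holomorphic in $(x',t)$, with
\begin{equation}\label{family}
\gamma_x=\gamma,\qquad\gamma_{x'}(0)=x',\qquad
a(\gamma_{x'}(t))=a(x')+t\,v(x').
\end{equation}

Let $J$ be the set of indices $j$ such that some simple contact is centred on
$R_j$. For $j\in J$, the image of $da$ defines a nonconstant map
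$\nu_j\colon\widetilde R_j\to\pp^1$. Let $d_j$ be its degree. From now on we fix
a basis of $T_0A$, and we denote by $(w_0,w_1)$ the corresponding linear
coordinates at any point of $A$.

\begin{step}{\em At most $202K^2$ simple contacts have the same
direction.}\label{st:direction}\smallskip\\
If $R_j$ is not contracted, then $\nu_j=[dw_0:dw_1]$, so $d_j\le2g(R_j)-2$. If
$R_j$ is contracted to a point, then the coordinates $w_0,w_1$ at that point
induce two sections of $\OO_{R_j}(-R_j)$ that define $\nu_j$, so
$d_j\le-R_j^2$. By Lemma \ref{numerical} (ii) and \eqref{contracted},
$\sum_{j\in J}d_j\le101K^2$. The simple contacts with direction $v$ are centred
at points of the sets $\nu_j^{-1}(v)$, and there are at most two at each point.
\end{step}

Set $k:=415$.

\begin{step}{\em There are an absolute constant $N$ and a nonzero form
$$\sigma(x,v)=\sum_{i=0}^N\sigma_i(x)\,v_0^{N-i}v_1^i,\qquad
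\sigma_i\in H^0(kK),$$
such that for every $C\in\mathcal C$ the restriction of $\sigma(\cdot,v_C)$ to
$\widetilde C$ vanishes to order at least $2k$ at every simple
contact.}\label{st:section}\smallskip\\
We impose linear conditions on $\sigma$ for each $j\in J$. Below, $O(\cdot)$
involves absolute constants only; in particular they do not depend on $N$.

Let first $E=R_j$ be contracted, and take the coordinates $w_0,w_1$ at $a(E)$.
Then $\hat\sigma:=\sum\sigma_iw_0^{N-i}w_1^i$ is a section of $kK$ on a
neighbourhood of $E$, and it vanishes along $E$ to order at least $N$. We
require that it vanish to order at least $N+2k$. The number of conditions is at
most
\begin{equation}\label{count1}
\sum_{i=N}^{N+2k-1}h^0\bigl(\OO_E(kK-iE)\bigr)\le
2k\bigl(kKE-(N+2k)E^2+1\bigr).
\end{equation}
Along a simple contact centred on $E$ one has $(w_0,w_1)=tv$, where $v$ spans
$v_C$ and $t$ is a coordinate on the branch. So $\hat\sigma$ restricts to
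$t^N\sigma(\cdot,v)$, and we get the required vanishing.

Let now $R_j$ be not contracted. Then it is not rational, so $KR_j\ge1$. Choose
$\tau_0,\tau_1,\tau_2\in H^0(5K)$ such that $z_1:=\tau_1/\tau_0$ and
$z_2:=\tau_2/\tau_0$ are local coordinates at a general point of $R_j$, with
$\tau_0$ not vanishing there. Set
$$M:=\divi(\tau_0^4\,dz_1\wedge dz_2)\in|21K| .$$
This divisor is effective, it is at least $\divi(\tau_0)$, and it does not
contain $R_j$. The vector fields $\partial/\partial z_i$ have poles bounded by
$M$, so they map $H^0(\OO_S(bM))$ to $H^0(\OO_S((b+2)M))$. Consequently the
following rational functions have poles bounded by $5kM$:
\begin{itemize}
\item the partial derivatives of $w_0,w_1$ of orders $1,\dots,2k$;
\item the partial derivatives of the $\sigma_i/\tau_0^{k/5}$ of orders
$0,\dots,2k-1$.
\end{itemize}
Their restrictions to $\widetilde R_j$ have degree $O(KR_j)$. The same holds for
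$\nu:=dw_1/dw_0$, which represents $\nu_j$, since $d_j\le2KR_j$.

At a general point $x\in R_j$, the function $w_1-\nu(x)w_0$ has a critical point
with nondegenerate Hessian $Q$. Consider the formal arcs
$z(t)=z(x)+\sum_{i\ge1}\zeta_it^i$, with $\zeta_i\in\C^2$, that are mapped by
$a$ to $a(x)+t(1,\nu(x))$. The vector $\zeta_1$ satisfies $dw_0(\zeta_1)=1$ and
$Q(\zeta_1,\zeta_1)=0$, which leaves at most two possibilities. For $i\ge2$, the
equations of the arc express $dw_0(\zeta_i)$ and $Q(\zeta_1,\zeta_i)$ as
universal polynomials in $\zeta_1,\dots,\zeta_{i-1}$, in $\nu(x)$, and in the
derivatives of $w_0,w_1$ of order at most $i+1$. The linear forms $dw_0$ and
$Q(\zeta_1,\cdot)$ are independent, because the second is nonzero and vanishes
on $\zeta_1$. So $\zeta_i$ is determined.

These arcs are therefore parametrized by a dense open subset of a smooth
complete curve $Z$, possibly disconnected, of degree at most $2$ over
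$\widetilde R_j$. For $i<2k$ the entries of $\zeta_i$ are rational functions on
$Z$. They are obtained from functions of degree $O(KR_j)$ by solving one
equation of degree at most $2$ and performing a bounded number of field
operations. So they have degree $O(KR_j)$ too. It follows that the coefficients
of $1,t,\dots,t^{2k-1}$ in
$$\sum_{i=0}^N\bigl(\sigma_i/\tau_0^{k/5}\bigr)(z(t))\;\nu(x)^i$$
lie in $H^0(\OO_Z(\mathfrak d+N(\nu)_\infty))$, where $\mathfrak d$ is an
effective divisor of degree $O(KR_j)$ that does not depend on $\sigma$. We
require that these coefficients vanish. The number of conditions is at most
\begin{equation}\label{count2}
4kNd_j+O(KR_j).
\end{equation}
For a simple contact centred at $x\in R_j$, these conditions say that
$\sigma(\gamma_{x'}(t),v(x'))$ is divisible by $t^{2k}$ when $x'$ is general in
the family \eqref{family}. By continuity the same holds for $x'=x$.

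Add up \eqref{count1} and \eqref{count2} over $j\in J$. By \eqref{contracted}
and Lemma \ref{numerical} (ii), the total number of conditions is at most
$$(198kN+8kN+c_0)K^2=(206kN+c_0)K^2,$$
with $c_0$ an absolute constant. On the other hand
$h^0(kK)\ge\frac12k(k-1)K^2=207kK^2$, so the forms $\sigma$ fill a space of
dimension greater than $207kNK^2$. Any integer $N\ge c_0/k$ will do.
\end{step}

\begin{step}{\em Conclusion.}\smallskip\\
By Steps \ref{st:high} and \ref{st:two}, the orders of the contacts that are not
simple add up to at most $486K^2$. So the curves $C\in\mathcal C$ with at most
$\frac12KC$ simple contacts have total degree at most $972K^2$.

Let $\mathcal C'$ be the set of the remaining curves. For $C\in\mathcal C'$, the
section $\sigma(\cdot,v_C)$ of Step \ref{st:section} has more than $kKC$ zeros on
$\widetilde C$, hence it vanishes on $C$. In other words $C\times\{v_C\}$ lies on
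the divisor of $\sigma$ in $S\times\pp^1$. Let $T$ be a component of this
divisor. Write $T\sim L+eF$, where $L$ is pulled back from $S$ and $F$ is the
class of $S\times\{v\}$; note that $e\ge0$ and $KL\ge0$. We claim that the curves
$C\in\mathcal C'$ with $C\times\{v_C\}\subset T$ have total degree at most
\begin{equation}\label{component}
(2e+1)KL+404\,eK^2 .
\end{equation}

If $T=D\times\pp^1$, then $C=D$ and the claim is clear. If $T=S\times\{v\}$, it
follows from Step \ref{st:direction}, because $KC$ is less than twice the number
of simple contacts of $C$.

In the remaining case $T$ maps onto both factors. The expression
$$\theta:=s\,(v_0\,\partial/\partial w_0+v_1\,\partial/\partial w_1)$$
defines a holomorphic vector field on $S\times\pp^1$ with coefficients in
$\OO(K+F)$. Applying $\theta$ to local equations of $T$, we obtain a section
$\theta_T$ of $\OO_T(T+K+F)$. It vanishes on each curve
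$C\times\{v_C\}\subset T$, since $\theta$ is tangent to that curve.

The section $\theta_T$ is not identically zero. Otherwise $T$ would contain the
germ of the integral curve of $\theta$ through its general point $(x,v)$. The
image in $A$ of the algebraic curve $T\cap(S\times\{v\})$ would then contain a
germ of line with direction $v$, so $v$ would be the direction of an elliptic
subgroup. There are only countably many such directions, whereas $T$ maps onto
$\pp^1$.

As $K$ is nef, the total degree of the curves in question is at most
$$K\cdot T\cdot(T+K+F)=(2e+1)KL+eK^2,$$
and the claim holds.

Finally, as $T$ runs over the components we have $\sum e\le N$ and
$\sum KL\le kK^2$. So by \eqref{component} the total degree of $\mathcal C'$ is
at most $\bigl((2N+1)k+404N\bigr)K^2$.
\end{step}

Since $k$ and $N$ are absolute constants, Theorem \ref{main} follows.

\section{Examples}\label{sec:examples}

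Throughout this section $E$ is an elliptic curve. The first example shows that
the order of growth in Theorem \ref{main} is the right one. The second exhibits
the situation for which Step \ref{st:section} is designed. The third concerns
the constant $m_n$.

\begin{ex}[Linearly many special curves]
In $E\times E$ take $2b$ distinct fibres of the first projection and two
distinct fibres of the second. Their sum $G$ lies in $|2L|$ for an ample $L$ with
$L^2=2b$. Let $S$ be the minimal resolution of the corresponding double cover.
Then $K_S$ is the pull back of $L$, so $S$ is minimal of general type with
$K_S^2=4b$ and $q=2$. There are $4b$ rational curves over the nodes of $G$ and
$2b+2$ elliptic curves over its components. The elliptic curves have total degree
$LG=K_S^2$.
\end{ex}

\begin{ex}[Elliptic curves in many directions, off the ramification divisor]
Choose $b\ge2$ distinct elliptic subgroups of $E\times E$, and let $G$ be the
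sum of four distinct translates of each. Then $G\in|2L|$, where $L$ is twice an
ample divisor, so $|L|$ is free. Take $D\in|L|$ smooth, transversal to $G$ and
disjoint from its singular points. A general member $B$ of the pencil spanned by
$G$ and $2D$ is smooth, by Bertini's theorem and because $G$ is smooth at the
base points.

The double cover $S$ defined by $B\in|2L|$ has ample canonical class, with
$K_S^2=2L^2$ and $q=2$. On each component of $G$ the equation of $B$ is the
square of a section of $L$. So each component splits on $S$ into two elliptic
curves, all of whose contacts are simple. We obtain $8b$ elliptic curves in $b$
different directions, none of them contained in $R$, of total degree
$2LG=2K_S^2$.
\end{ex}

\begin{ex}[Dependence on the dimension]
Let $n\ge4$ and let $h$ be an odd rational function of degree $2$ on $E$. For
$r\ge3$, let $Y_r\subset E^r$ be the closure of
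$\{h(z_1)+\dots+h(z_r)=0\}$. It is birational to a $(\Z/2)^r$-cover of a
hyperplane, built from $r$ double covers whose branch divisors have no common
component, so it is irreducible. Its class is $2H_r$, where $H_r$ is the product
polarization. Being an ample divisor, it is of general type by Proposition
\ref{ueno}.

Let $X$ be a resolution of $Y_{n+1}$ and let $H$ be the pull back of $H_{n+1}$.
The Albanese image of $X$ is birational to $Y_{n+1}$, so Theorem \ref{higher}
applies. By adjunction $H^{n-1}K_X\le4(n+1)!$. For $i<j$, the variety $Y_{n+1}$
contains the divisor
$$\Bigl\{z_i+z_j=0,\ \sum_{l\ne i,j}h(z_l)=0\Bigr\}\cong E\times Y_{n-1},$$
and it is smooth at the general point of this divisor. The strict transforms of
these $\binom{n+1}2$ prime divisors are not of general type, and each has degree
$4(n-1)\,(n-1)!$ with respect to $H$. The degrees add up to
$2(n-1)\,(n+1)!$. Hence a member of $|mK_X|$ can contain all of them only if
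$m\ge(n-1)/2$.
\end{ex}

\end{document}
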